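\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{\mathrm{i}\partial\bar\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\step}[2]{\par\medskip\noindent\emph{Step #1: #2}\par\nobreak\smallskip}

\title{Kodaira dimension and small values of holomorphic one-forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a local and quantitative form of the theorem of Popa and Schnell on zeros of holomorphic one-forms. On a ball of radius $R$ in the universal cover of a smooth projective variety of general type, the infimum of the norm of any holomorphic one-form is at most $Ce^{-cR}$ times its supremum. We give a relative version that contains the original theorem, a version for several forms, and a version for noncompact K\"ahler manifolds of bounded geometry, which applies to leaves of foliations.
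\end{abstract}
\maketitle

\section{Introduction}

A holomorphic one-form on a smooth complex projective variety of general type always has a zero. This was proved by Zhang \cite{Zha} when the canonical bundle is ample, by Hacon and Kov\'acs \cite{HK} for minimal varieties, by Luo and Zhang \cite{LZ} for threefolds, and by Popa and Schnell \cite{PS} in general. Wei \cite{Wei} treated logarithmic forms, Villadsen \cite{Vil} found a proof based on cohomology jump loci, and Pietig \cite{Pie} recently carried that proof over to compact K\"ahler manifolds. When a good minimal model exists, varieties with nowhere vanishing one-forms are described birationally in \cite{Chu,HWZ,Pie}.

These results concern forms defined globally on a compact manifold. We show that the phenomenon is already visible on a large ball in a covering space. The one-forms on such a ball need not be closed, and need not come from an abelian variety.

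We write line bundles additively. Compact manifolds carry fixed K\"ahler metrics, and their covering spaces carry the lifted metrics.

\begin{theorem}\label{thm:A}
Let $f\colon X\to Y$ be a holomorphic map from a connected compact K\"ahler manifold to a smooth projective variety. Assume that $H^0(X,dK_X-f^*L)\neq0$ for some $d\ge1$ and some ample line bundle $L$ on $Y$. Let $\wt Y$ be the universal cover of $Y$, and write $f$ also for the projection $\wt X=X\times_Y\wt Y\to\wt Y$. Then there are constants $C,c>0$ such that
\[
\inf_{f^{-1}(B)}|f^*\omega|\le Ce^{-cR}\sup_B|\omega|
\]
for every ball $B\subset\wt Y$ of radius $R$ centred on $f(\wt X)$ and every holomorphic one-form $\omega$ on $B$. If $Y$ is an abelian variety, the same holds with $e^{-cR^2}$ in place of $e^{-cR}$.
\end{theorem}

Take $Y$ abelian and $\omega$ translation invariant, and let $R\to\infty$. Then $f^*\omega$ has a zero on $X$. This is \cite[Theorem 2.1]{PS}, which is the main theorem of \cite{Vil}, together with its extension to K\"ahler $X$ in \cite[Theorem 1.3]{Pie}. Taking $f$ to be the identity gives the statement in the abstract. The exponential rate is optimal in general, as the form $dz$ on the Poincar\'e disc shows.

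The bound of \cite{PS} on the number of pointwise independent one-forms also has a local version. Recall that the numerical dimension $\kappa_\sigma(X)\ge\kappa(X)$ is the largest integer $j\ge0$ such that $\limsup_m h^0(X,mK_X+A)/m^j>0$ for some ample $A$, and is $-\infty$ if there is none \cite{Nak}.

\begin{theorem}\label{thm:B}
Let $X$ be a smooth projective variety and let $k>\dim X-\kappa_\sigma(X)$. Then there are $C,c>0$ such that
\[
\inf_B|\omega_1\wedge\dots\wedge\omega_k|\le Ce^{-cR}\prod_{i=1}^k\sup_B|\omega_i|
\]
for every ball $B$ of radius $R$ in the universal cover of $X$ and all holomorphic one-forms $\omega_1,\dots,\omega_k$ on $B$.
\end{theorem}

The range of $k$ is optimal, as one sees from products of abelian varieties with varieties of general type.

For a single form, we do not need a compact quotient at all. A K\"ahler manifold has \emph{bounded geometry} if every point is the centre of a holomorphic chart onto the unit ball in which the metric, its inverse and its derivatives of each order are bounded independently of the point. Such a manifold is complete.

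\begin{theorem}\label{thm:C}
Let $M$ be a connected K\"ahler manifold of bounded geometry whose K\"ahler form is the curvature of a Hermitian line bundle $A$. Assume that $dK_M-A$ has a nonzero bounded holomorphic section for some $d\ge1$. Then for each $o\in M$ there are $C,c>0$ such that $\inf_B|\omega|\le Ce^{-cR}\sup_B|\omega|$ for every $R>0$ and every holomorphic one-form $\omega$ on $B=B(o,R)$.
\end{theorem}

Say that $\omega$ has \emph{subexponential growth} if $\sup_{B(o,R)}|\omega|\le e^{o(R)}$.

\begin{corollary}\label{cor}\leavevmode
\begin{enumerate}
\item Let $M$ be a connected covering space of a smooth projective variety of general type, or a connected K\"ahler manifold of bounded geometry whose Ricci curvature has a negative upper bound. Then every holomorphic one-form of subexponential growth on $M$ satisfies $\inf_M|\omega|=0$.
\item Let $\mathcal F$ be a regular holomorphic foliation on a smooth projective variety, with $K_{\mathcal F}=\det T_{\mathcal F}^*$ big. Then every holomorphic section of $T_{\mathcal F}^*$ has a zero.
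\end{enumerate}
\end{corollary}

We do not know whether the growth condition in (1) can be dropped, or whether completeness can replace bounded geometry.

Here is the plan of the proof. When $X$ is compact and $K_X$ is ample, a one-form without zeros has an exact Koszul complex, and this contradicts the Akizuki--Nakano vanishing theorem \cite{Zha,HK}. On a noncompact manifold, a lower bound for $|\omega|$ only gives a \emph{bounded} null-homotopy, whereas vanishing theorems apply to \emph{square integrable} forms. To pass from one to the other, we need a volume form of finite total mass that is still positively curved as a metric on the canonical bundle. On a covering space of exponential growth, such a form must decay at a definite rate. We build it from pluricanonical sections, and this is the main point of the paper (Proposition \ref{prop:decay}). A cut-off version of the Koszul argument then gives the exponential estimate (Proposition \ref{prop:main}).

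The construction of the sections combines three known ideas: sections with high vanishing order on infinite covers (see \cite{Kol}), exponential decay of Bergman projections (see \cite{Delin,LuZ}), and the H\"older iteration from the $L^{2/m}$ extension theorem of Berndtsson and P\u aun \cite{BP}. Theorems \ref{thm:B} and \ref{thm:C} need only $L^2$ methods. For Theorem \ref{thm:A} we also use the cyclic covers of Viehweg--Zuo \cite{VZ} and Popa--Schnell \cite{PS}, Saito's decomposition theorem, and the $L^2$ vanishing argument for Hodge bundles found in \cite{DH,Kim}.

\section{The proof}

Sections of holomorphic bundles are holomorphic unless we say otherwise. The curvature $\Theta(L)$ of a Hermitian line bundle is normalized so that $\ddb\log|t|^2=-\Theta(L)$ away from the zeros of a section $t$. The letters $C,c$ denote positive constants that may change from line to line but never depend on $R$ or on the one-forms.

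Let $(M,\gamma)$ be a connected K\"ahler manifold of bounded geometry, and fix $o\in M$. Cover $M$ by the quarter-size balls $B_a$ of a uniformly locally finite family of the given charts. A partition of unity gives a smooth function $r\ge0$ such that $r-\dist(o,\cdot)$, $dr$ and $\ddb r$ are bounded. Volume grows at most exponentially, so there is $h>0$ with
\begin{equation}\label{eq:growth}
\sum_a\sup_{B_a}e^{-hr}<\infty .
\end{equation}
Fix $a_0>0$ with $a_0^2\,\mathrm i\partial r\wedge\db r\le\gamma/4$. Pullbacks of $r$ are again called $r$.

Apart from Hodge bundles, all our Hermitian bundles are either pulled back from compact manifolds, or built from $T_M$ and a line bundle of curvature $\gamma$. On the half-size balls they have holomorphic frames in which the metric, its inverse and its derivatives are uniformly bounded. Hence the Cauchy estimates hold with uniform constants, and so does the mean value inequality for any positive power of the norm of a section.

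We use the $L^2$ estimate in the following form \cite[Th\'eor\`eme 5.1]{Dem}. Let $G$ be a line bundle on a complete K\"ahler $n$-fold, with a singular metric of curvature at least $\alpha$, where $\alpha$ is a continuous semipositive $(1,1)$-form. If $v$ is a $\db$-closed, locally $L^2$, $G$-valued $(n,1)$-form with $\int|v|_\alpha^2<\infty$, then
\begin{equation}\label{eq:L2}
v=\db u\quad\text{for some $u$ with}\quad\int|u|^2\le\int|v|^2_\alpha .
\end{equation}
All we need to know about the right side is that $|\db w\wedge t|_\alpha^2\le\lambda|t|^2$ whenever $t$ is a $G$-valued $(n,0)$-form and $w$ is a real function with $\mathrm i\partial w\wedge\db w\le\lambda\alpha$.

\begin{lemma}\label{lem:pole}
Suppose $\gamma=\Theta(A)$. Then $qA$ has a nonzero bounded section for all large $q$. If $M$ is noncompact, then for each $x\in M$ and each integer $\ell\ge1$ there is a quasi-plurisubharmonic function $\psi\le0$ on $M$ such that $\ddb\psi\ge-\gamma$, $\psi\le\ell\log\dist(x,\cdot)^2+O(1)$ near $x$, and $\psi$ is bounded outside a compact set.
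\end{lemma}

\begin{proof}
Let $\mathcal H$ be the space of $L^2$ sections of $qA$. By the mean value inequality, each $t\in\mathcal H$ satisfies $\sup|t|\le C\|t\|$ and tends to zero at infinity. For large $q$, the usual application of \eqref{eq:L2} with a cut-off logarithmic pole gives, for each $y\in M$, a section with $|t(y)|=1$ and $\|t\|\le C$. So the Bergman density $\mathcal B(y)=\sup_{\|t\|\le1}|t(y)|^2$ lies between two positive constants.

Let $\mathcal B'$ be the Bergman density of the subspace of sections that vanish to order $q\ell$ at $x$. This subspace has finite codimension. Thus $\mathcal B-\mathcal B'$ is a finite sum of functions $|t|^2$ with $t\in\mathcal H$, and tends to zero at infinity. Take $\psi=q^{-1}\log(\mathcal B'/\sup\mathcal B)$.
\end{proof}

The next proposition produces the decaying sections. What matters is that the rate of decay has order $m^{-1/2}$, while the twist by $A$ costs only $1/m$ in curvature.

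\begin{proposition}\label{prop:decay}
Suppose $\gamma=\Theta(A)$. Let $f\colon M'\to M$ be a proper holomorphic map from a connected complete K\"ahler manifold with $\int_{M'}e^{-hr}<\infty$. Let $m\ge2$, and suppose that $mK_{M'}+f^*A$ has a nonzero bounded section. Then it has a nonzero section $s$ with
\[
\int_{M'}|s|^{2/m}e^{a_0r/\sqrt m}<\infty .
\]
\end{proposition}

\begin{proof}
We may assume that $M'$ is noncompact. Put $n=\dim M'$ and $a=a_0/\sqrt m$. Let $s$ be any nonzero section of $mK_{M'}+f^*A$. Multiply the metric of $G=(m-1)K_{M'}+f^*A$ by $|s|^{-2(m-1)/m}$. The new metric has curvature at least
\[
(m-1)\Theta(K_{M'})+f^*\gamma-\frac{m-1}m\bigl(m\Theta(K_{M'})+f^*\gamma\bigr)=\frac1mf^*\gamma .
\]
Let $\mathcal H$ be the Hilbert space of sections $t$ of $K_{M'}+G$ with $\|t\|^2=\int|t|^2|s|^{-2(m-1)/m}<\infty$.

\step1{The space $\mathcal H$ is nonzero.}
Choose $x'$ with $s(x')\neq0$, and take $\psi$ from Lemma \ref{lem:pole} with $x=f(x')$ and $\ell=2mn$. Since $f$ is proper, $\psi\circ f$ is bounded outside a compact set. Multiply the metric of $G$ further by $e^{-\psi\circ f/2m}$. Its curvature is then at least $\alpha=f^*\gamma/2m$, and the weight is not integrable at $x'$.

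Let $\chi$ be the pullback of a compactly supported smooth function on $M$ that equals $1$ on a large compact set. Then $v=\db\chi\wedge s$ has compact support, $\psi\circ f$ is bounded on this support, and $|v|^2_\alpha\le C|s|^{2/m}$ in the new metric. Solve $\db u=v$ by \eqref{eq:L2}. Near $x'$ the solution $u$ is holomorphic, so $u(x')=0$. As $\psi\le0$, the section $s_1=\chi s-u$ lies in $\mathcal H$, and $s_1(x')\ne0$.

\step2{There is a nonzero $s'\in\mathcal H$ with $\|e^{ar}s'\|<\infty$.}
Let $\Pi$ be the orthogonal projection onto $\mathcal H$. Take a nonzero, compactly supported, continuous function $\chi_1\ge0$, and put $s'=\Pi(\chi_1s_1)$. Then $\langle s',s_1\rangle=\langle\chi_1s_1,s_1\rangle>0$, so $s'\ne0$.

For $j\ge1$ the function $w=aj\tanh(r/j)$ is bounded and satisfies $\mathrm i\partial w\wedge\db w\le f^*\gamma/4m$. For $t\in\mathcal H$, the minimal solution of $\db u=\pm\db w\wedge e^{\pm w}t$ is $(1-\Pi)(e^{\pm w}t)$. By \eqref{eq:L2} its norm is at most $\frac12\|e^{\pm w}t\|$. Equivalently,
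\begin{equation}\label{eq:angle}
\|(1-\Pi)(e^{\pm w}t)\|^2\le\tfrac13\|\Pi(e^{\pm w}t)\|^2 .
\end{equation}
Put $y=\Pi(e^ws')$. The operator $t\mapsto\Pi(e^{-w}t)$ on $\mathcal H$ is bounded and coercive, so $y=\Pi(e^{-w}t)$ for some $t\in\mathcal H$. Applying \eqref{eq:angle} to $s'$ and to $t$, we get
\[
\tfrac23\|y\|^2\le|\langle e^ws',e^{-w}t\rangle|=|\langle\chi_1s_1,t\rangle|\le\|e^w\chi_1s_1\|\cdot\tfrac2{\sqrt3}\|y\| .
\]
Hence $\|e^ws'\|\le\frac2{\sqrt3}\|y\|\le2\|e^w\chi_1s_1\|$. Now let $j\to\infty$.

\step3{Iteration.}
Put $I(s,b)=\int|s|^{2/m}e^{br}$ for $b\in\mathbb R$. H\"older's inequality gives
\[
I\Bigl(s',\frac{2a}m+\frac{m-1}mb\Bigr)\le\|e^{ar}s'\|^{2/m}\,I(s,b)^{(m-1)/m}.
\]
Start from a bounded section and $b=-h$, and repeat the passage from $s$ to $s'$. The exponents converge to $2a$, so they exceed $a$ after finitely many steps.
\end{proof}

We turn to the vanishing argument, in a setting that covers all three theorems. Let $(M,\gamma)$ be connected, of bounded geometry and of dimension $e\ge1$. Let $p\in\{1,2\}$, and allow $r\ge0$ to be any smooth proper function for which $dr$ and $\ddb(r^p)$ are bounded. Suppose we have Hermitian line bundles $P,N,L_0,\dots,L_q$, nonzero bounded sections $t_i$ of $L_i$, and numbers $c_i>0$ such that
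\begin{enumerate}
\item[(a)] $\Theta(N)\ge0$ and $\Theta(P)+\Theta(N)-\sum c_i\Theta(L_i)\ge c\gamma$;
\item[(b)] $\int_M|t_0|^{2c'}e^{br^p}<\infty$ for some $0<c'<c_0$ and $b>0$.
\end{enumerate}
Scale the $t_i$ so that $u_i=\log|t_i|^2\le-1$. Let $U$ be the complement of their zeros, and put
\[
\rho=-\sum u_i,\qquad\gamma_U=\gamma+\sum u_i^{-2}\,\mathrm i\partial u_i\wedge\db u_i .
\]
The Hermitian metric $\gamma_U$ on $U$ is complete, because the proper function $r+\sum\log(-u_i)$ has bounded gradient. Scaling the $t_i$ further changes $\rho$ and $\gamma_U$ only by bounded factors.

Let $(E=\bigoplus E^j,\theta)$ be the graded Higgs bundle of a polarized variation of Hodge structure on $U$, with its Hodge metric, and put $D=\db+\theta$. The Higgs field lowers $j$; let $E^{\mathrm{top}}$ be the piece with $j$ maximal. Finally, let $\sigma\neq0$ be a holomorphic $e$-form on $U$ with values in $E^{\mathrm{top}}(-P)$.

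\begin{proposition}\label{prop:main}
In this setting, fix integers $n\ge1$ and $l\ge0$. Then there is $c>0$ with the following property for all large $R$. Let $\omega$ be a holomorphic $N$-valued one-form on $\{r<R\}$ with $|\omega|\le1$. Let $\beta_1,\dots,\beta_n$ be smooth $(e-1)$-forms on $U\cap\{r<R\}$, where $\beta_j$ has values in $E(-P-jN)$, and put $\beta_{n+1}=0$. If
\begin{equation}\label{eq:chain}
\omega\wedge\beta_1=\sigma,\qquad D\beta_j+\omega\wedge\beta_{j+1}=0,\qquad|\beta_j|_{\gamma_U}\le\Lambda\rho^l\qquad(1\le j\le n),
\end{equation}
then $\Lambda\ge e^{cR^p}$.
\end{proposition}

\begin{proof}
\leavevmode
\step1{A volume estimate.}
We claim that
\begin{equation}\label{eq:volume}
\int_U\rho^{2l}\exp\Bigl(\sum c_iu_i+\frac b2r^p\Bigr)\gamma_U^e<\infty .
\end{equation}
The function $\psi=-\sum1/u_i$ is continuous and bounded on $M$. On $U$ we have
\[
\ddb\psi=\sum\bigl(2|u_i|^{-3}\,\mathrm i\partial u_i\wedge\db u_i-u_i^{-2}\Theta(L_i)\bigr),
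\]
so $C\gamma+\ddb\psi\ge\gamma_U/\rho$ there. In particular $\psi$ is $C\gamma$-plurisubharmonic on $M$. The Chern--Levine--Nirenberg inequality now gives $\int_{B_a\cap U}\rho^{-e}\gamma_U^e\le C$, uniformly in $a$. Next, $\rho^{2l+e}\exp(\sum c_iu_i)\le C|t_0|^{2c'}$, because $c'<c_0$ and all $c_i$ are positive. Finally, (b) and the mean value inequality give $\sum_a\sup_{B_a}|t_0|^{2c'}e^{br^p/2}<\infty$. These three estimates prove \eqref{eq:volume}.

\step2{Vanishing in degree $e-1$.}
For $1\le j\le n$ and a small $b'>0$ with $(n+1)b'\le b/2$, put
\[
\varphi_j=\sum\bigl(c_iu_i-\log(-u_i)\bigr)+jb'r^p .
\]
Multiply the metric of $-P-jN$ on $U$ by $e^{\varphi_j}$. Its curvature becomes $-\gamma_j$, where
\[
\gamma_j=\Theta(P)+j\Theta(N)-\sum\bigl(c_i+|u_i|^{-1}\bigr)\Theta(L_i)+(\gamma_U-\gamma)+jb'\,\ddb(r^p).
\]
Take $b'$ small and scale the $t_i$ so that all $|u_i|$ are large. By (a), each $\gamma_j$ is then a K\"ahler form uniformly equivalent to $\gamma_U$, and so it is complete.

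Let $\|\cdot\|_j$ be the $L^2$ norm on forms with values in $E(-P-jN)$ defined by $\gamma_j$ and the new bundle metric. The K\"ahler identities for Higgs bundles \cite[\S\S1--2]{Sim} and the flatness of the variation give the Bochner--Kodaira--Nakano identity. Here the curvature is minus the K\"ahler form, so the curvature term acts on $k$-forms as multiplication by $e-k$. Thus
\[
\|Dy\|_j^2+\|D^*y\|_j^2\ge\|y\|_j^2
\]
for compactly supported smooth forms $y$ of degree $e-1$. By completeness, this holds on the common domain of the maximal extension of $D$ and its adjoint. Project onto $\ker D$ and its orthogonal complement. It follows that every $(e-1)$-form $y$ with $y$ and $Dy$ in $L^2$ can be written as
\begin{equation}\label{eq:split}
y=D\alpha+\varepsilon,\qquad\|\alpha\|_j\le\|y\|_j,\qquad\|\varepsilon\|_j\le\|Dy\|_j .
\end{equation}

\step3{Descending through the chain.}
Let $\chi$ be a cut-off function with $|d\chi|\le C$ that equals $1$ on $\{r\le R-2\}$ and $0$ on $\{r\ge R-1\}$. Put $\omega'=\chi\omega$ and $\lambda=e^{-b'(R-2)^p/2}$. Since $\varphi_{j+1}-\varphi_j=b'r^p$, we have
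\begin{equation}\label{eq:shift}
\|\omega'\wedge y\|_j\le C\|y\|_{j+1},\qquad\|\db\omega'\wedge y\|_j\le C\lambda\|y\|_{j+1}.
\end{equation}
The form
\[
\kappa_j=D(\chi\beta_j)+\omega'\wedge\chi\beta_{j+1}=\db\chi\wedge\beta_j+(\chi^2-\chi)\,\omega\wedge\beta_{j+1}
\]
is supported in $\{r\ge R-2\}$. So \eqref{eq:volume} gives $\|\chi\beta_j\|_j\le C\Lambda$ and $\|\kappa_j\|_j\le C\Lambda\lambda$.

We show by descending induction, starting from $\alpha_{n+1}=\alpha_{n+2}=\varepsilon_{n+1}=0$, that
\[
\chi\beta_j=D\alpha_j+\omega'\wedge\alpha_{j+1}+\varepsilon_j,\qquad\|\alpha_j\|_j\le C\Lambda,\qquad\|\varepsilon_j\|_j\le C\Lambda\lambda .
\]
Assume this for $j+1$, and put $y=\chi\beta_j-\omega'\wedge\alpha_{j+1}$. Since $\omega'\wedge\omega'=0$,
\[
Dy=\kappa_j-\db\omega'\wedge\alpha_{j+1}-\omega'\wedge\varepsilon_{j+1}.
\]
By \eqref{eq:shift} we get $\|y\|_j\le C\Lambda$ and $\|Dy\|_j\le C\Lambda\lambda$. Now \eqref{eq:split} completes the inductive step.

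For $j=1$ we obtain $\chi^2\sigma=\omega'\wedge D\alpha_1+\omega'\wedge\varepsilon_1$. The form $D\alpha_1$ has no component of type $(e-1,0)$ with values in $E^{\mathrm{top}}$, because $\db$ raises the antiholomorphic degree and $\theta$ lowers the Hodge index. Hence $\chi^2\sigma$ is a component of $\omega'\wedge\varepsilon_1$. Integrating over a fixed ball that is relatively compact in $U$, we get $1\le C\Lambda\lambda$ for large $R$.
\end{proof}

To check condition (b), we will always put $\eta=m^{-2/3}$ and use the following observation. Suppose that $\int e^{-hr}<\infty$ and that $m$ is large in terms of $a_0$ and $h$. Then
\begin{equation}\label{eq:b}
\int|t_0|^{2/m}e^{a_0r/\sqrt m}<\infty\quad\Longrightarrow\quad\text{(b) holds for $p=1$ and any }c_0\ge\frac{1-2\eta}m .
\end{equation}
Indeed, put $c'=(1-3\eta)/m$ and $b=(1-3\eta)a_0/\sqrt m-3\eta h$. Then $b>0$, and Young's inequality gives $|t_0|^{2c'}e^{br}\le|t_0|^{2/m}e^{a_0r/\sqrt m}+e^{-hr}$. Such a section $t_0$ is also bounded, by the mean value inequality.

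For Theorems \ref{thm:B} and \ref{thm:C}, the forms $\beta_j$ come directly from the Koszul complex.

\begin{lemma}\label{lem:koszul}
Assume (a) and (b) with $p=1$. Suppose that $P=\det V$ for a vector bundle $V$ of rank $e$ with a bounded holomorphic map $V\to\Omega^1_M$ that is generically an isomorphism. If $R$ is large and a section $\omega$ of $V\otimes N$ on $\{r<R\}$ satisfies $\delta\le|\omega|\le1$, then $\delta\le Ce^{-cR}$.
\end{lemma}

\begin{proof}
Assume $\delta>0$, and scale the map $V\to\Omega_M^1$ to have norm at most $1$. Let $\iota$ be contraction with $\langle\,\cdot\,,\omega\rangle/|\omega|^2$, acting on the exterior algebra of $V\oplus\Omega^{0,1}_M$ with line bundle coefficients. Then $\omega\wedge\iota y=y$ whenever $\omega\wedge y=0$. Let $\mathbf 1$ be the canonical section of $(\det V)(-P)$, and put
\[
\beta_1=\iota\mathbf 1,\qquad\beta_{j+1}=-\iota\db\beta_j .
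\]
Thus $\beta_j$ is a $(0,j-1)$-form with values in $(\bigwedge^{e-j}V)(-P-jN)$, and $\beta_{e+1}=0$. We have $\omega\wedge\beta_1=\mathbf 1$. Inductively $\omega\wedge\db\beta_j=-\db(\omega\wedge\beta_j)=0$, and hence $\omega\wedge\beta_{j+1}=-\db\beta_j$. The Cauchy estimates give $|\beta_j|\le C\delta^{-C}$ on $\{r<R-C\}$.

Now map everything to differential forms by $V\to\Omega^1_M$, and let $\sigma\neq0$ be the image of $\mathbf 1$. Proposition \ref{prop:main}, for the trivial variation, gives $C\delta^{-C}\ge e^{cR}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We may assume $\dim M\ge1$. Let $t_1$ be the given section of $dK_M-A$, and let $m$ be a large multiple of $d$. Multiplying $t_1^{m/d}$ by a nonzero bounded section of $(1+m/d)A$ from Lemma \ref{lem:pole}, we get a nonzero bounded section of $mK_M+A$. Let $t_0$ be the section given by Proposition \ref{prop:decay} for $f=\mathrm{id}$.

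Take $P=K_M$, $N$ trivial, $c_0=(1-\eta)/m$ and $c_1=\eta/d$. The form in (a) is $\bigl(\eta/d-(1-\eta)/m\bigr)\gamma$, which is positive for large $m$. Condition (b) holds by \eqref{eq:b}. Apply Lemma \ref{lem:koszul} with $V=\Omega^1_M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) For a covering of a variety of general type, Theorem \ref{thm:C} applies with $A$ the pullback of an ample bundle, by Kodaira's lemma. In the second case, $\Theta(K_M)$ is a K\"ahler form of bounded geometry that is uniformly equivalent to the given one. So the theorem applies with $A=K_M$ and $d=1$. In both cases, let $R\to\infty$.

(2) Choose an ample $A$, a nonzero section of $dK_{\mathcal F}-A$, and a leaf $M$ on which this section does not vanish identically. Finitely many foliation charts cover the variety, so $M$ has bounded geometry for the metric induced by a positive curvature form of $A$. A nowhere vanishing section of $T_{\mathcal F}^*$ would restrict to a one-form on $M$ whose norm lies between two positive constants. This contradicts Theorem \ref{thm:C}.
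\end{proof}

To treat several forms, we combine them into one form with values in a line bundle.

\begin{lemma}\label{lem:big}
Let $X$ be a smooth projective $n$-fold and let $n-\kappa_\sigma(X)<k\le n$. Then there are a birational morphism $\mu\colon Z\to X$ from a smooth projective variety and a line bundle $N$ on $Z$, generated by $k$ sections, such that $\mu^*K_X+N$ is big.
\end{lemma}

\begin{proof}
Choose a very ample $A$ that computes $\kappa_\sigma=\kappa_\sigma(X)$, and very general sections $z_1,\dots,z_k$ of $2A$. Put $X_j=\{z_1=\dots=z_j=0\}$. We claim that for $0\le j\le k-1$, either $K_X|_{X_j}$ is big or $\limsup_m h^0(X_j,mK_X+A)/m^{\kappa_\sigma}>0$.

This holds for $j=0$. If $K_X|_{X_j}$ is big, then so is its restriction to the very general hypersurface $X_{j+1}$. If it is not big, then $mK_X-A$ has no sections on $X_j$, so sections of $mK_X+A$ restrict injectively to $X_{j+1}$. This proves the claim. Since $\dim X_{k-1}\le\kappa_\sigma$, both alternatives imply that $K_X|_{X_{k-1}}$ is big. By semicontinuity, $K_X$ is big on every smooth complete intersection of this type.

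Let $Z$ be the blow-up of $X_k$, and let $N$ be the pullback of $\mathcal O(1)$ under $[z_1:\dots:z_k]\colon Z\to\mathbb P^{k-1}$. Then $\mu^*K_X$ is big on the generic fibre, so $\mu^*K_X+jN$ is big for large $j$. Adding the pseudoeffective class $(j-1)\mu^*K_X$ shows that $\mu^*K_X+N$ is big.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We may assume $k\le\dim X$. Deck transformations act cocompactly on the universal cover $\wt X$, so it suffices to treat balls with a fixed centre and large radius. Take $Z$ and $N$ from Lemma \ref{lem:big}, with generating sections $z_1,\dots,z_k$ and the semipositive metric for which $\sum|z_i|^2=1$. Put $P=\mu^*K_X$. Choose an ample $H$ on $Z$ and a nonzero section $t_1$ of $d(P+N)-H$ for some $d\ge1$.

There is an ample $A$ on $X$ such that $mK_X+A$ has sections for infinitely many $m$. For a large such $m$, apply Proposition \ref{prop:decay} to the identity of $\wt X$, and pull the resulting section back to a section $t_0$ on $M=Z\times_X\wt X$. By the mean value inequality on $\wt X$, it satisfies the hypothesis of \eqref{eq:b}. With $c_0=(1-\eta)/m$ and $c_1=\eta/d$, the class in (a) is
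\[
(1-\eta)N+\frac\eta dH-\frac{1-\eta}m\mu^*A .
\]
This is ample for large $m$, so (a) holds for a suitable metric on $P$.

Normalize $\sup_B|\omega_i|=1$, and put $\delta=\inf_B|\omega_1\wedge\dots\wedge\omega_k|$. The section $\omega=\sum\omega_i\otimes z_i$ of $\mu^*\Omega_X^1\otimes N$ satisfies $c\delta\le|\omega|\le C$. Apply Lemma \ref{lem:koszul} with $V=\mu^*\Omega^1_X$.
\end{proof}

Assume from now on the hypotheses of Theorem \ref{thm:A}, with $f$ nonconstant, and put $n=\dim X$. We may suppose that the K\"ahler form of $Y$ is $\Theta(L)$. Fix $o\in f(\wt X)$, and choose $r$, $h$ and $a_0$ on $\wt Y$ as at the start of this section. If $Y$ is abelian, we take $\Theta(L)$ translation invariant and $r=(1+|z-o|^2)^{1/2}$. The canonical bundle need not be positive along the fibres of $f$, so we move the argument to a base on which it is. This requires a covering construction.

\begin{lemma}\label{lem:cover}
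For every large multiple $m$ of $d$ there are a connected compact K\"ahler manifold $X'$, a smooth projective variety $Z$, and maps
\[
\mu\colon X'\to X,\qquad g\colon X'\to Z,\qquad\nu\colon Z\to Y,\qquad f\mu=\nu g,
\]
such that $\mu$ is surjective and generically finite, and $g$ is surjective and smooth outside a simple normal crossing divisor $\Delta\subset Z$. Moreover, there is a line bundle $P$ on $Z$ with the following properties.
\begin{enumerate}
\item There is a nonzero map $g^*P\to\mu^*K_X$.
\item The bundle $mP-(m/d)\nu^*L$ has a nonzero section $t_1$, and $P$ is big.
\item On some component $\wt Z$ of $Z\times_Y\wt Y$, the bundle $mP+\nu^*L$ has a nonzero section $t_0$ with $\int_{\wt Z}|t_0|^{2/m}e^{a_0r/\sqrt m}<\infty$. If $Y$ is abelian, we can arrange that $|t_0|\le Ce^{-cr^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s_*$ be a nonzero section of $dK_X-f^*L$. Then $mK_X+f^*L$ has a nonzero section for every large multiple $m$ of $d$. Choose $q\ge0$ such that $f_*(mK_X+f^*L)\otimes L^{\otimes q}$ is globally generated, and a basis $s_0,\dots,s_J$ of its space of sections. Let $Z_0\subset Y\times\mathbb P^J$ be the image of the meromorphic map $(f,[s_0:\dots:s_J])$.

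By the Bloch--Gieseker construction \cite{BG}, there is a generically finite cover $Z\to Z_0$, with $Z$ smooth and projective, on which $\mathcal O(1)-(q+1)\nu^*L=mP$ for a line bundle $P$. Take the fibre product over $Z_0$ of $Z$ with the graph of $X\dashrightarrow Z_0$, and let $X'$ resolve a component that dominates $X$ and $Z$. If $z_i$ are the coordinates on $\mathbb P^J$, then $\mu^*s_i=\zeta\,g^*z_i$ for a nonzero section $\zeta$ of $m(\mu^*K_X-g^*P)$. Replace $X'$ by a resolution of a component of the cover obtained by taking an $m$-th root of $\zeta$. This gives (1). Further blow-ups of $Z$ and $X'$ produce $\Delta$. The manifold $X'$ is projective over $X$, hence K\"ahler.

Next we descend sections from $X$ to $Z$. Let $V\subset Y$ be a coordinate ball, and let $s$ be a section of $mK_X+f^*L$ on $f^{-1}(V)$. By Cartan's Theorem B, $s=\sum f^*\phi_i\,s_i$ for sections $\phi_i$ of $-qL$ on $V$. Then $t=\sum\nu^*\phi_i\,z_i$ is a section of $mP+\nu^*L$ on $\nu^{-1}(V)$. It is characterized by $\mu^*s=\zeta\,g^*t$, so the construction glues. For $V'\Subset V$, the open mapping theorem for the surjection $(\phi_i)\mapsto s$ of Fr\'echet spaces and the mean value inequality give
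\begin{equation}\label{eq:descent}
\sup_{\nu^{-1}(V')}|t|^{2/m}\le C\int_{f^{-1}(V)}|s|^{2/m}.
\end{equation}

Descending $s_*^{m/d}$ in local frames of $L$ gives $t_1$. The bundle $mP+(q+2)\nu^*L=\mathcal O(1)+\nu^*L$ is big. Adding a suitable positive rational multiple of the divisor of $t_1$ shows that $P$ is big. This proves (2).

For (3), apply Proposition \ref{prop:decay} to a component of $\wt X$, mapping to $\wt Y$. Extend the resulting section by zero to $\wt X$ and descend it to $t_0$. Cover $Y$ by finitely many sets $V'$ and sum \eqref{eq:descent} over their lifts to $\wt Y$; this gives the required integrability. If $Y$ is abelian, then $L$ has a nowhere vanishing section on $\wt Y$ of norm at most $Ce^{-cr^2}$. In that case we take for $t_0$ the product of $t_1$ with the $(1+m/d)$-th power of this section.
\end{proof}

Put $e=\dim Z\ge1$. Let $E=\bigoplus_{j=0}^{n-e}E^j$ be the graded Hodge bundle of the Deligne extension, with residues in $[0,1)$, of the polarized variation $R^{n-e}g_*\mathbb C$ on $Z\setminus\Delta$. Let $\theta$ be its logarithmic Higgs field. The Hodge norm of a local section of $E$ grows at most like a power of the logarithm of a local equation of $\Delta$ \cite{CKS}.

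Let $T$ be the total space of $\nu^*\Omega_Y^1$, and put
\[
S=\{(z,\xi)\in T\mid f^*\xi\text{ vanishes at some point of }f^{-1}(\nu(z))\},\qquad W=T\setminus S .
\]
The set $S$ is closed, analytic and conic, hence algebraic, and it contains the zero section. Let $\tau$ be the tautological section $(z,\xi)\mapsto\nu^*\xi$ of the pullback of $\Omega_Z^1$ to $T$. Omitting pullbacks from the notation, we have a complex of algebraic vector bundles on $T$, in degrees $0$ to $e$:
\[
\mathcal C=\bigl(\Omega_Z^\bullet(\log\Delta)\otimes E(-P),\ \theta+\tau\wedge\bigr).
\]

The next lemma replaces the Koszul complex. Its first step follows the construction in \cite{PS}.

\begin{lemma}\label{lem:hodge}
There are a nonzero section $\sigma$ of $K_Z(\Delta)\otimes E^{n-e}(-P)$ on $Z$ and a smooth element $\beta$ of total degree $e-1$ in the Dolbeault complex of $\mathcal C|_W$ such that
\[
(\db+\theta+\tau\wedge)\beta=\sigma .
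\]
On each compact subset of $T$ we have $|\beta|\le C\dist(\cdot,S)^{-C}$, for smooth metrics on $T$ and on the terms of $\mathcal C$.
\end{lemma}

\begin{proof}
\leavevmode
\step1{A section whose class in $\mathbb H^e(W,\mathcal C)$ vanishes.}
Put $\mathcal A=\Sym T_Z$, and consider the complexes of graded modules
\[
C_{X'}=\Omega_{X'}^\bullet\otimes g^*\mathcal A\,[n],\qquad C_E=\Omega_Z^\bullet(\log\Delta)\otimes E\otimes\mathcal A\,[e].
\]
The differential is the wedge product with the tautological one-form of $T^*Z$, plus $\theta$ in the second case. We give $\Omega^i_{X'}\otimes\mathcal A_k$ the degree $k+n-i$, and $\Omega_Z^i(\log\Delta)\otimes E^j\otimes\mathcal A_k$ the degree $k+n-i-j$. The parts of degree zero are then the sheaves $K_{X'}$ and $K_Z(\Delta)\otimes E^{n-e}$. We use three facts.
\begin{enumerate}
\item[(i)] The complex $\mathbf Rg_*C_{X'}$ is the associated graded of the direct image of the filtered right $\mathcal D$-module $K_{X'}$ \cite{Lau}.
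\item[(ii)] This direct image is strict, its cohomology modules $\mathcal M^i$ underlie polarizable Hodge modules, and the relative hard Lefschetz theorem holds. See \cite[Th\'eor\`eme 5.3.1]{Sai88} for projective $X'$ and \cite[Theorem 1]{Sai22} for K\"ahler $X'$. By Deligne's criterion \cite{Del}, it follows that $\mathbf Rg_*C_{X'}\cong\bigoplus_i\operatorname{gr}^F\mathcal M^i[-i]$.
\item[(iii)] The complex $C_E$ is a resolution of $\operatorname{gr}^F\mathcal M^0(*\Delta)$, where $\mathcal M^0(*\Delta)$ carries the Hodge filtration of the direct image from $Z\setminus\Delta$ \cite[Proposition 3.11]{Sai90}.
\end{enumerate}
Projecting to $\operatorname{gr}^F\mathcal M^0$ and using the filtered map $\mathcal M^0\to\mathcal M^0(*\Delta)$, we get a morphism $\mathbf Rg_*C_{X'}\to C_E$ in the derived category of graded $\mathcal A$-modules. Over $Z\setminus\Delta$ it is an isomorphism on zeroth cohomology.

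The nonzero map $g^*P\to\mu^*K_X\to K_{X'}$ therefore gives a composition
\[
P\otimes\mathcal A\to\mathbf Rg_*C_{X'}\to C_E .
\]
This morphism is determined by its part of degree zero, which is a nonzero section $\sigma$ as in the statement. Take the derived tensor product over $\mathcal A$ with $\mathcal A'=\Sym\nu^*T_Y$. By the projection formula, the middle term becomes $\mathbf Rg_*(\Omega_{X'}^\bullet\otimes g^*\mathcal A')[n]$. Since our map to $K_{X'}$ factors through $\mu^*K_X$, the first arrow now factors through
\[
\mathbf Rg_*(\mu^*\Omega_X^\bullet\otimes g^*\mathcal A')[n].
\]
The Koszul complex in parentheses is exact at $(x',\xi)$ whenever $f^*\xi\ne0$ at $\mu(x')$. So its direct image has coherent cohomology supported on $S$.

All these objects are graded. They define complexes with coherent cohomology on the projectivization of $T$, where GAGA applies. Restricting to the complement of $S$, we see that $\sigma$ has class zero in the algebraic hypercohomology group $\mathbb H^e(W,\mathcal C)$.

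\step2{A primitive of moderate growth.}
Choose finitely many sections $F_a$ of an ample line bundle on $T$ such that the sets $\{F_a\neq0\}$ are affine and have union $W$. By Step 1, $\sigma$ is the total differential of an algebraic \v Cech cochain $(y_{a_0\dots a_k})$ for this cover, where $y_{a_0\dots a_k}$ has values in $\mathcal C^{e-1-k}$. Choose $\ell$ larger than all pole orders of this cochain with respect to the $F_a$. Put $G=\sum|F_a|^{2\ell}$ and $\chi_a=|F_a|^{2\ell}/G$. The standard map from the \v Cech complex to the Dolbeault complex gives, with the usual signs,
\[
\beta=\sum_k\pm\sum_{a_0,\dots,a_k}\chi_{a_0}\,\db\chi_{a_1}\wedge\dots\wedge\db\chi_{a_k}\wedge y_{a_0\dots a_k}.
\]
Both $\chi_a$ and $\db\chi_a$ contain the factor $F_a^\ell$. Hence the product of $\beta$ with a power of $G$ extends smoothly to $T$. The equation for $\beta$ holds where all $F_a$ are nonzero, and so on $W$ by continuity. The estimate follows from the \L ojasiewicz inequality for $G$.
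\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By cocompactness, it suffices to treat the balls $B=B(o,R)$ with $R$ large. Apply Lemma \ref{lem:cover} with $m$ large in terms of $d$, $a_0$ and $h$. We will use Proposition \ref{prop:main} on $M=\wt Z$, with $N$ trivial.

Let $H$ be ample on $Z$. Since $P$ is big, $d'P-H-\Delta$ has a nonzero section $t_2$ for some $d'\ge1$. Let $t_3,\dots,t_q$ define the components of $\Delta$, and put
\[
c_0=\frac{1-2\eta}m,\qquad c_1=\frac\eta m,\qquad c_2=\dots=c_q=\frac\eta{d'} .
\]
The class in (a) is
\[
\Bigl(\frac\eta d-\frac{1-2\eta}m\Bigr)\nu^*L+\frac\eta{d'}H .
\]
It is ample, so (a) holds for a suitable metric on $P$. By \eqref{eq:growth} we have $\int_{\wt Z}e^{-hr}<\infty$, so (b) holds with $p=1$ by \eqref{eq:b}. If $Y$ is abelian, then (b) holds with $p=2$, because $|t_0|\le Ce^{-cr^2}$. We take for $E$ and $\sigma$ the pullbacks of those in Lemma \ref{lem:hodge}.

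Let $\omega$ be a holomorphic one-form on $B$. We may assume that $\sup_B|\omega|$ is a fixed small constant, so that $|\nu^*\omega|\le1$, and that $\delta=\inf_{f^{-1}(B)}|f^*\omega|>0$. The form $\omega$ defines a holomorphic map $\hat\omega$ from $\{r<R-C\}\subset\wt Z$ to $T$, with $\hat\omega^*\tau=\nu^*\omega$. Its image lies in a fixed compact set, and its differential is bounded by the Cauchy estimates.

This image has distance at least $c\delta$ from $S$. Indeed, suppose that $(z',\xi)\in S$ is at a small distance $\epsilon$ from $\hat\omega(z)$, and lift $z'$ to a point near $z$. Then $|\omega(\nu(z'))-\xi|\le C\epsilon$. As $f^*\xi$ vanishes at a point of $\wt X$ over $\nu(z')$, we get $\delta\le C\epsilon$.

We can therefore pull back the element $\beta$ of Lemma \ref{lem:hodge}. On $U\cap\{r<R-C\}$ this gives an $(e-1)$-form $\hat\beta$ with values in $E(-P)$ such that
\[
D\hat\beta+\nu^*\omega\wedge\hat\beta=\sigma .
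\]
In local frames of $\Omega_Z^\bullet(\log\Delta)\otimes E(-P)$, its coefficients are $(0,*)$-forms bounded by $C\delta^{-C}$. The equations of the components of $\Delta$ are among the $t_i$, so the logarithmic one-forms in these frames have $\gamma_U$-norm at most $C\rho$. Together with the Hodge norm estimate, this gives $|\hat\beta|_{\gamma_U}\le C\delta^{-C}\rho^l$ for a fixed $l$.

Give weight $i+j$ to forms of holomorphic degree $i$ with values in $E^j$. Then $D$ preserves the weight, the wedge product with $\nu^*\omega$ raises it by one, and $\sigma$ has weight $n$. The weights occurring in $\hat\beta$ lie between $0$ and $n-1$. So the components $\beta_j$ of $\hat\beta$ of weight $n-j$ satisfy \eqref{eq:chain} for the form $\nu^*\omega$, with $\Lambda=C\delta^{-C}$. Proposition \ref{prop:main} gives $C\delta^{-C}\ge e^{c(R-C)^p}$, and hence $\delta\le Ce^{-cR^p}$.
\end{proof}

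\begin{thebibliography}{HWZ24}

\bibitem[BG71]{BG} S. Bloch and D. Gieseker, \emph{The positivity of the Chern classes of an ample vector bundle}, Invent. Math. 12 (1971).

\bibitem[BP10]{BP} B. Berndtsson and M. P\u aun, \emph{Bergman kernels and subadjunction}, arXiv:1002.4145.

\bibitem[Chu24]{Chu} B. Church, \emph{Nowhere vanishing 1-forms on varieties admitting a good minimal model}, arXiv:2410.22753.

\bibitem[CKS86]{CKS} E. Cattani, A. Kaplan and W. Schmid, \emph{Degeneration of Hodge structures}, Ann. of Math. 123 (1986).

\bibitem[Del68]{Del} P. Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES 35 (1968).

\bibitem[Del98]{Delin} H. Delin, \emph{Pointwise estimates for the weighted Bergman projection kernel in $\mathbb C^n$, using a weighted $L^2$ estimate for the $\db$ equation}, Ann. Inst. Fourier 48 (1998).

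\bibitem[Dem82]{Dem} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\db$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

\bibitem[DH24]{DH} Y. Deng and F. Hao, \emph{Vanishing theorem for tame harmonic bundles via $L^2$-cohomology}, Compos. Math. 160 (2024).

\bibitem[HK05]{HK} C. D. Hacon and S. J. Kov\'acs, \emph{Holomorphic one-forms on varieties of general type}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).

\bibitem[HWZ24]{HWZ} F. Hao, Z. Wang and L. Zhang, \emph{Good minimal models with nowhere vanishing holomorphic 1-forms}, arXiv:2412.12582.

\bibitem[Kim23]{Kim} H. Kim, \emph{$L^2$-approach to the Saito vanishing theorem}, arXiv:2306.00313.

\bibitem[Kol95]{Kol} J. Koll\'ar, \emph{Shafarevich maps and automorphic forms}, Princeton University Press, 1995.

\bibitem[Lau83]{Lau} G. Laumon, \emph{Sur la cat\'egorie d\'eriv\'ee des $\mathcal D$-modules filtr\'es}, Lecture Notes in Math. 1016, Springer, 1983.

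\bibitem[LZ05]{LZ} T. Luo and Q. Zhang, \emph{Holomorphic forms on threefolds}, Contemp. Math. 386 (2005).

\bibitem[LZ13]{LuZ} Z. Lu and S. Zelditch, \emph{Szeg\H o kernels and Poincar\'e series}, arXiv:1309.7088.

\bibitem[Nak04]{Nak} N. Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs 14, 2004.

\bibitem[Pie26]{Pie} S. Pietig, \emph{Holomorphic 1-forms without zeros on K\"ahler manifolds}, arXiv:2610.40097.

\bibitem[PS14]{PS} M. Popa and C. Schnell, \emph{Kodaira dimension and zeros of holomorphic one-forms}, Ann. of Math. 179 (2014).

\bibitem[Sai88]{Sai88} M. Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS 24 (1988).

\bibitem[Sai90]{Sai90} M. Saito, \emph{Mixed Hodge modules}, Publ. RIMS 26 (1990).

\bibitem[Sai22]{Sai22} M. Saito, \emph{Some remarks on decomposition theorem for proper K\"ahler morphisms}, arXiv:2204.09026.

\bibitem[Sim92]{Sim} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).

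\bibitem[Vil21]{Vil} M. B. Villadsen, \emph{Kodaira dimension and zeros of holomorphic one-forms, revisited}, arXiv preprint, February 2021.

\bibitem[VZ01]{VZ} E. Viehweg and K. Zuo, \emph{On the isotriviality of families of projective manifolds over curves}, J. Algebraic Geom. 10 (2001).

\bibitem[Wei20]{Wei} C. Wei, \emph{Logarithmic Kodaira dimension and zeros of holomorphic log-one-forms}, Math. Ann. 378 (2020).

\bibitem[Zha97]{Zha} Q. Zhang, \emph{Global holomorphic one-forms on projective manifolds with ample canonical bundles}, J. Algebraic Geom. 6 (1997).

\end{thebibliography}
\end{document}
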